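\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[hmargin=1.3in,vmargin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\p}[1]{\bigskip\noindent\emph{#1.}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\boldmath #1}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T_n}
\newcommand{\B}{\mathcal B_n}
\newcommand{\Y}{\mathcal Y}
\newcommand{\tS}{\widetilde S}

\title{The normal closure of the $n$th powers of Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a hyperbolic surface of finite type with fundamental group $\pi$. We show that there is a constant $n_0$, independent of $S$, such that for every odd $n\ge n_0$ the $n$th powers of Dehn twists generate the kernel of the outer action of the mapping class group on the Burnside quotient $\pi/\pi^n$. We also show that the conjugation relations give a presentation of this subgroup. This answers a question of Ivanov for all large odd exponents in every genus at once.
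\end{abstract}

\maketitle

\section{Introduction}
Humphries \cite{Hum} proved that the squares of Dehn twists generate the level 2 mapping class group of a closed surface. We ask for a similar description of the subgroup generated by the $n$th powers.

Let $S$ be a compact connected oriented surface with $\chi(S)<0$, other than a pair of pants, and let $\pi:=\pi_1(S)$. Let $\Mod(S)$ be its mapping class group, where boundary components are treated as punctures. A \emph{curve} is an isotopy class of essential, nonperipheral, unoriented simple closed curves. Define
\[
\T:=\langle T_a^n : a \text{ a curve}\rangle,\qquad \B:=\pi/\pi^n,
\]
where $\pi^n$ is generated by the $n$th powers of all elements of $\pi$. The map $T_a^n$ changes a loop by inserting copies of $a^{\pm n}$. Hence $\T$ has trivial image in $\Out(\B)$. Humphries' theorem says that $\mathcal T_2$ is the whole kernel. For large exponents, the closest result concerns a much larger quotient of $\pi$.

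\begin{theorem}[Coulon--Sisto--Wilton \cite{CSW}]\label{thm:old}
Let $S$ be closed, and let $\Gamma(n)$ be the quotient of $\pi$ by the $n$th powers of simple closed curves. For suitable large values of $n$, the group $\Out(\Gamma(n))$ is the quotient of the extended mapping class group by $\T$.
\end{theorem}

In this paper, we show that the torsion group $\B$ already detects $\T$, and that the bound on the exponent need not depend on the surface.

\begin{theorem}\label{main1}
There is a constant $n_0$ such that for every $S$ and every odd $n\ge n_0$,
\[
\T=\ker\big(\Mod(S)\to\Out(\B)\big).
\]
\end{theorem}

Since $\B$ is a quotient of $\Gamma(n)$, this also shows that $\Mod(S)/\T$ embeds in $\Out(\Gamma(n))$ for all odd $n\ge n_0$.

If $S$ has boundary, then $\B$ is a free Burnside group $B(r,n)$. Coulon and Hilion \cite{CH} showed that an exponentially growing element of $\Out(F_r)$ has infinite order in $\Out(B(r,n))$ when $n$ is odd and large in terms of that element. To our knowledge, the kernel of $\Out(F_r)\to\Out(B(r,n))$ for a fixed large $n$ was not known for any $r\ge2$. The one-holed torus gives the case $r=2$.

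\begin{corollary}\label{cor:F2}
For odd $n\ge n_0$, the kernel of $\mathrm{GL}_2(\Z)=\Out(F_2)\to\Out(B(2,n))$ is the normal closure of $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$.
\end{corollary}

\begin{question}
What is the kernel of $\Out(F_r)\to\Out(B(r,n))$ when $r\ge3$?
\end{question}

Our next theorem determines the relations in $\T$. Ivanov \cite[Question 12]{Iva} asked whether the obvious relations among the $T_a^n$ are a complete set. Funar \cite{Fun14} conjectured that this holds on closed surfaces of genus $g$ when $n\ge3$ and $g\ge4$, or $n\ge4$ and $g\in\{2,3\}$. Dahmani \cite{Dah} proved it when $n$ is a multiple of an integer depending on the surface. That result does not provide any one exponent that works in all genera.

\begin{theorem}\label{main2}
For every $S$ and every odd $n\ge n_0$, the assignment $Z_a\mapsto T_a^n$ gives an isomorphism
\[
\big\langle\, Z_a \ (a\text{ a curve})\ \big|\ Z_aZ_bZ_a^{-1}=Z_{T_a^n(b)}\,\big\rangle\cong\T.
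\]
\end{theorem}

Some lower bound on $n$ is needed. For $n\le5$, the quotient of the three-strand braid group by the $n$th powers of its generators is finite \cite{Cox}. So if $c$ bounds a one-holed torus, a nonzero power of $T_c^n$ is a product of $n$th powers of nonseparating twists and their inverses. This cannot follow from the conjugation relations, which preserve the exponent sum of the separating generators.

We also obtain the abelianization. The last statement below was conjectured in \cite{Fun14}.

\begin{corollary}\label{cor:H1}
For odd $n\ge n_0$, the group $H_1(\T;\Z)$ is free abelian on the set of $\T$-orbits of curves. If $S$ is closed, it has infinite rank.
\end{corollary}

\p{An important ingredient}
We define a complex modeled on the one that L.~Chen and W.~Chen \cite{CC} used for the normal closure of a homological genus 0 bounding pair map, building on their work with Lanier \cite{CCL}. They form a complex whose vertices are the curves with a given value of an algebraic invariant, and whose edges are realized by conjugates of the normal generator. Connectivity of this complex gives transitivity on curves, which then identifies the normal closure. We take the conjugacy class in $\B$ as the invariant. For a curve $y$, let $C_n^y$ be the following complex.
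\begin{itemize}
\item vertex: a curve $x$ that is conjugate to $y^{\pm1}$ in $\B$;
\item edge: $x$ is joined to $T_a^n(x)$ for every curve $a$.
\end{itemize}

\begin{theorem}\label{thm:conn}
For odd $n\ge n_0$, the complex $C_n^y$ is path-connected. Thus two curves lie in the same $\T$-orbit if and only if they are conjugate in $\B$ up to inversion.
\end{theorem}

We do not compute $n_0$, and our use of Burnside groups requires $n$ to be odd.

\begin{question}
Does Theorem \ref{main2} hold for every $n\ge6$?
\end{question}

\p{Strategy and outline}
To connect $x$ to $y$, we find a curve $a$ around which $x$ twists more than $0.6n$ times, and we shorten $x$ by $T_a^{\pm n}$. General facts about Burnside groups give only about $n/2$ turns \cite{Cou18}, which is not enough. Indeed, $u^{(n-1)/2}v$ and $u^{-(n+1)/2}v$ are equal in $B(2,n)$. So a product of $n$ such factors is trivial, even when they are arranged in a cube-free pattern. The main work is to show that a \emph{simple} curve cannot hide a power in this way.

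In Section 2, we relate twisting to length. In Section 3, we recall the Delzant--Gromov approximation of $\B$ by hyperbolic groups and prove some lifting lemmas. In Section 4, we follow the lifts of a curve through this approximation and rule out hidden powers. In Section 5, we prove Theorem \ref{thm:conn}. We then apply the same shortening to a filling system of curves to get Theorem \ref{main1}, and use peak reduction to get Theorem \ref{main2}.

\section{Twisting numbers and lengths of curves}
Throughout the paper, $O(1)$ denotes a quantity bounded by a universal constant. In particular, the bound depends on neither $S$ nor $n$. The integer $n$ is odd and larger than a universal constant. In 2.1, we fix a metric. In 2.2, we discuss twisting numbers. In 2.3, we compute the effect of a twist on length.

\subsection{The metric}
Choose a pants decomposition of $S$. Give $S$ a hyperbolic metric with geodesic boundary in which all cuffs have length 1. Every closed geodesic then has length at least 1. Let $\mu$ consist of the interior cuffs together with, for each of them, a shortest curve that meets it and misses the other cuffs. The system $\mu$ fills $S$. Its curves have length $O(1)$ and pairwise intersection numbers $O(1)$.

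We write $\ell$ for length. A \emph{marking} is an image of $\mu$ under a mapping class, and its length is the sum of the lengths of its curves. Let $\tS\subset\mathbb H^2$ be the universal cover.

If $u,v\in\pi$ have distinct axes, then
\begin{equation}\label{eq:axes}
\text{the projection of one axis to the other has length at most }\ell(u)+\ell(v)+O(1).
\end{equation}
Otherwise the axes are very close along a segment of length $\ell(u)+\ell(v)$, and a nontrivial commutator of $u^{\pm1}$ and $v^{\pm1}$ moves a point by less than 1.

\subsection{Twisting numbers}
Let $v\in\pi$ be nontrivial and not a proper power, with axis $\alpha$. Let $\tau_\alpha$ be the orthogonal projection to $\alpha$, in a linear coordinate for which $\tau_\alpha(vp)=\tau_\alpha(p)+1$. For a geodesic $\lambda$, let $I_\alpha(\lambda)$ be the interval $\tau_\alpha(\lambda)$. If $\lambda$ crosses $\alpha$, its \emph{twisting number} is $\tau_\alpha(\text{right endpoint})-\tau_\alpha(\text{left endpoint})$.

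\begin{lemma}\label{lem:plane}
Let $x$ be a curve, and suppose that $\alpha$ is not a lift of $x$.
\begin{enumerate}
\item A lift $\lambda$ of $x$ that does not cross $\alpha$ has $|I_\alpha(\lambda)|\le1$.
\item The lifts of $x$ that cross $\alpha$ have the same twisting number up to $O(1)$. Hence if two of them have endpoints on the same side of $\alpha$ whose projections agree up to $O(1)$, then their intervals $I_\alpha$ agree up to $O(1)$.
\item If $|I_\alpha(\lambda)|$ exceeds a universal constant for some lift $\lambda$ of $x$, then $\alpha$ is a lift of a curve.
\end{enumerate}
\end{lemma}
\begin{proof}
On each side of $\alpha$, the ideal points are ordered by $\tau_\alpha$. If (1) failed, then $\lambda$ would cross $v\lambda$. If two twisting numbers differed by more than 2, then one lift would cross a $\langle v\rangle$-translate of the other. This proves (1) and (2).

For (3), the axis $\alpha$ is nonperipheral by (1). Suppose that a translate $g\alpha$ crosses $\alpha$ at a point $p$. An ideal point whose projection is at distance $u$ from $p$ is seen from $p$ at angle $2\arctan e^{-u}$ from $\alpha$. By \eqref{eq:axes}, the crossing angle is therefore at least $e^{-\ell(v)-O(1)}$.

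Some $\langle v\rangle$-translate of $\lambda$ has endpoints that project on opposite sides of $p$, at distance at least $(|I_\alpha(\lambda)|/2-1)\ell(v)$. Seen from $p$, these endpoints differ from those of $\alpha$ by less than half the crossing angle. The same holds for $g\alpha$ and some translate of $g\lambda$. These two lifts of $x$ cross, which is a contradiction.
\end{proof}

For intersecting curves $a$ and $x$, let $t_a(x)$ be the twisting number of some lift of $x$ about a lift of $a$ that it crosses. We use the following standard facts, with a suitable convention for the direction of $T_a$.
\begin{enumerate}[label=(T\arabic*)]
\item We have $t_a(T_a^mx)=t_a(x)+m+O(1)$. If $b\ne a$ is disjoint from $a$, then $t_a(T_b^mx)=t_a(x)+O(1)$.
\item Up to $O(1)$, the difference $t_a(x)-t_a(x')$ is unchanged when a mapping class is applied to $a,x,x'$. It is $O(1+i(x,x'))$.
\item If $a,b,x$ pairwise intersect, then $\min\{|t_a(x)-t_a(b)|,\,|t_b(x)-t_b(a)|\}=O(1)$.
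\end{enumerate}
Minsky \cite[Lemma 3.5]{Min} showed that a change of metric changes $t_a(x)$ by the change in the normalized Fenchel--Nielsen twist about $a$, up to $O(1)$. This gives (T1) and the first part of (T2). Up to $O(1)$, the number $|t_a(x)-t_a(x')|$ is the annular distance of Masur and Minsky \cite{MM}, which gives the second part. Fact (T3) is Behrstock's inequality \cite{Beh}, with Leininger's universal constant \cite{Man}.

For a marking $z$, define $t_a(z)$ using any curve of $z$ that meets $a$. By (T2), this is well defined up to $O(1)$, and (T1)--(T3) hold with a marking in place of $x$. By \eqref{eq:axes}, we have $t_a(\mu)=O(1)$. So (T3) gives
\begin{equation}\label{eq:order}
\min\{|t_a(b)|,|t_b(a)|\}=O(1)\qquad\text{whenever } i(a,b)>0.
\end{equation}

\subsection{The effect of a twist on length}
\begin{lemma}\label{lem:length}
Let $z$ be a curve or a marking that meets $a$, and put $t:=t_a(z)$. Then
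\[
\ell(T_a^mz)-\ell(z)=i(a,z)\,\ell(a)\,\big(|t+m|-|t|+O(1)\big).
\]
In particular, if $|t|\ge0.51n$, then $T_a^{\pm n}$ shortens $z$ when the sign is opposite to that of $t$, and lengthens $z$ for the other sign.
\end{lemma}
\begin{proof}
It suffices to treat a curve. Deform the metric by a Fenchel--Nielsen twist of length $s\ell(a)$ about $a$, so that $z$ has length $\ell(T_a^mz)$ when $s=m$. By the cosine formula \cite{Ker}, the derivative of this length in $s$ is $\ell(a)\sum\cos\varphi$, summed over the angles $\varphi$ at which $z$ crosses $a$.

A geodesic with twisting number $u$ has $\cos\varphi=\tanh(\ell(a)u/2)$. By Minsky's lemma, $u=t+s+O(1)$. Since $\ell(a)\ge1$, the function $\cos\varphi-\operatorname{sign}(t+s)$ has $L^1$-norm $O(1)$. Integrating from $0$ to $m$ gives the formula.
\end{proof}

\section{Calculations about the Burnside quotient}
In 3.1, we state the results about $\B$ that we use. In 3.2, we compare distances in two consecutive steps of the approximation. These lemmas are in the spirit of the lifting arguments of Coulon \cite{Cou18}. In 3.3, we prove a lemma about conjugacy.

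\subsection{The approximating groups}
The \emph{cylinder} of a loxodromic isometry $h$ of a $\delta$-hyperbolic space is an $h$-invariant neighborhood, of width $O(\delta)$, of the quasi-geodesic lines joining its two fixed points at infinity.

\begin{theorem}[Delzant--Gromov, Coulon]\label{thm:DG}
There are universal positive constants $\delta,L,\epsilon,\rho$ and $\eta\le1/4$ with the following property. For every large odd $n$, there are groups $G_k$ acting on geodesic $\delta$-hyperbolic spaces $X_k$, for $k\ge0$, such that the statements below hold. Let $P_k$ be the set of loxodromic elements of $G_k$ that are not proper powers and have translation length at most $L$. Let $\Y_k$ be the set of their cylinders.
\begin{enumerate}
\item $G_0=\pi$, and $X_0$ is $\tS$ scaled down by a universal factor. The curves of $\mu$ are represented by elements of $P_0$.
\item Each $h\in P_k$ has stable translation length $\|h\|\ge\epsilon$ and generates the stabilizer of its cylinder. The $5\delta$-neighborhoods of distinct cylinders in $\Y_k$ meet in a set of diameter $O(1)$.
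\item $G_{k+1}=G_k/K_k$, where $K_k:=\langle h^n:h\in P_k\rangle$. The direct limit of the $G_k$ is $\B$.
\item $X_{k+1}=\dot X_k/K_k$, where $\dot X_k$ is obtained by scaling $X_k$ by $\eta$ and attaching a hyperbolic cone of radius $\rho$ along each $Y\in\Y_k$.
\item If $1\ne\kappa\in K_k$ and $z\in X_k$, then for some $h\in P_k$ the projections of $z$ and $\kappa z$ to the cylinder of $h$ are at distance at least $n\|h\|-O(1)$.
\item Elements of finite order in $G_k$ that become conjugate in $G_{k+1}$ are conjugate in $G_k$.
\end{enumerate}
\end{theorem}

The construction is due to Delzant and Gromov \cite{DG}. We use the form in \cite{Cou14} and \cite[Proposition 6.1]{Cou16}, where the geometric constants are fixed first and $n$ is then any sufficiently large odd integer. Part (6) is also in \cite[Proposition 6.1]{Cou16}. Part (5) is the Greendlinger lemma of \cite{Cou18}; see also \cite{CS}.

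For a torsion-free hyperbolic group, the constants in these references depend only on three features of the initial action: the hyperbolicity constant, a lower bound for translation lengths, and a bound for the overlap of axes of short elements. By 2.1, all three are universal here. The initial scaling factor may be decreased without changing $L$, which gives the second statement of (1). From now on, the bounds $O(1)$ are also independent of $k$.

\subsection{Distances in one step}
Fix $k$, and write $X,K,d$ for $X_k,K_k$ and the metric of $X_k$. For $Y\in\Y_k$, choose a generator $h=h_Y$ of its stabilizer and a point $o\in Y$. Let $\tau_Y(z)$ be the least integer $j$ that minimizes $d(z,h^jo)$, and put $\tau_Y(z,z'):=\tau_Y(z')-\tau_Y(z)$. We make these choices once in each orbit of cylinders, so that $\tau_{gY}(gz,gz')=\tau_Y(z,z')$.

The usual properties of projections in a hyperbolic space, together with Theorem \ref{thm:DG}(2), give the following.
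\begin{enumerate}[label=(H\arabic*)]
\item We have $\tau_Y(h^jz)=\tau_Y(z)+j$ and $\tau_Y(z,z')=O(1+d(z,z'))$. On any other cylinder, $\tau_Y$ is constant up to $O(1)$.
\item Along a geodesic, $\tau_Y$ is monotone up to $O(1)$. We have
\[
d(z,z')\le d(z,Y)+\|h\|\,|\tau_Y(z,z')|+d(Y,z')+O(1).
\]
If $|\tau_Y(z,z')|$ exceeds a universal constant, this is an equality up to $O(1)$. In that case $[z,z']$ passes within $O(1)$ of $h^jo$ for every $j$ between $\tau_Y(z)$ and $\tau_Y(z')$.
\end{enumerate}

The distance $\dot d$ in $\dot X_k$ between two points of $X$ is the infimal cost of a chain of steps joining them. A step inside $X$ costs $\eta$ times its length. A step across a cone joins two points of one cylinder and costs at most $2\rho$. Call it \emph{long} if it costs exactly $2\rho$. Every other step has $d$-length bounded by a universal multiple of its cost. We subdivide steps inside $X$, so that all steps cost at most $2\rho$.

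Thus $\dot X_k$ is uniformly quasi-isometric to the space obtained from $X$ by giving each cylinder diameter 1. By Kapovich--Rafi \cite[Proposition 2.6]{KR}, this operation on uniformly quasiconvex subsets gives a uniformly hyperbolic space, in which the old geodesics are uniformly Hausdorff close to the new ones. We obtain:
\begin{enumerate}[label=(H\arabic*),start=3]
\item Every point $w$ of a geodesic $[z,z']$ of $X$ is within $\dot d$-distance $O(1)$ of any chain from $z$ to $z'$ of cost at most $\dot d(z,z')+1$. Hence $\dot d(z,w)+\dot d(w,z')\le\dot d(z,z')+O(1)$.
\end{enumerate}

\begin{lemma}\label{lem:apex}
If $|\tau_Y(z,z')|$ exceeds a universal constant, then $\dot d(z,h_Y^jz')\le\dot d(z,z')$ for every $j$.
\end{lemma}
\begin{proof}
Take a chain from $z$ to $z'$ of cost arbitrarily close to $\dot d(z,z')$. If it has a long step across the cone over $Y$, apply $h_Y^j$ to the part after that step. The cost does not increase. So it suffices to show that $\tau_Y(z,z')=O(1)$ when there is no such step.

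In that case (H1) shows that $\tau_Y$ changes by $O(1+\text{cost})$ along any subchain. Fix a large universal constant $M$. The subchain between the first and last points within $\dot d$-distance $M$ of $Y$ has cost $O(1)$. Apart from two steps, the rest consists of at most two subchains that stay outside this neighborhood. By (H3), the geodesic of $X$ joining the ends of such a subchain stays far from $Y$. By (H2), the function $\tau_Y$ changes by $O(1)$ along it.
\end{proof}

\begin{lemma}\label{lem:green}
Let $\kappa\in K$.
\begin{enumerate}
\item If $\kappa\ne1$ and $z\in X$, there is a cylinder $Y$ with $|\tau_Y(z,\kappa z)|\ge n-O(1)$. Moreover, one of the elements $\omega=h_Y^{\pm n}$ satisfies $d(z,\omega\kappa z)\le d(z,\kappa z)-1$.
\item If $\kappa Y\ne Y$, there is a cylinder $Y'\ne Y,\kappa Y$ with $|\tau_{Y'}(Y,\kappa Y)|\ge n-O(1)$.
\item If $|\tau_Y(z,z')|\le0.9n$ for all $Y\in\Y_k$, then the images of $z$ and $z'$ in $X_{k+1}$ are at distance $\dot d(z,z')$.
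\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Theorem \ref{thm:DG}(5) and (H2).

For (2), choose $z\in Y$ with $\tau_Y(z,\kappa Y)=O(1)$. Choose $\kappa'\in\kappa\langle h_Y^n\rangle$ with $|\tau_{\kappa Y}(z,\kappa'z)|\le n/2$. Apply (1) to $\kappa'$ and $z$. The resulting cylinder can be neither $Y$ nor $\kappa Y$.

For (3), we must show that $\dot d(z,z')\le\dot d(z,\kappa z')$ for all $\kappa\in K$. If $\kappa\neq1$, apply (1) to $\kappa$ and $z'$. Then $|\tau_Y(z,\kappa z')|\ge0.1n-O(1)$. By Lemma \ref{lem:apex}, replacing $\kappa$ by $\omega\kappa$ does not increase $\dot d(z,\kappa z')$. It decreases $d(z',\kappa z')$ by at least 1. After finitely many replacements, we reach $\kappa=1$.
\end{proof}

We have equivariant 1-Lipschitz maps $\tS\to X_k$. For points of $\tS$, we write $d_k$, $\dot d_k$ and $\tau_Y$ for the corresponding functions of their images. Thus
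\[
d_{k+1}\le\dot d_k\le d_k/4.
\]
Call a pair $p,p'\in\tS$ \emph{$k$-tame} if $|\tau_Y(p,p')|\le0.8n$ for all $Y\in\Y_j$ and all $j<k$.

\begin{lemma}\label{lem:tame}
If $p,p'$ is $k$-tame, then every point $q$ of the hyperbolic segment $[p,p']$ satisfies
\[
d_k(p,q)+d_k(q,p')\le d_k(p,p')+O(1).
\]
Consequently, the image of this segment in $X_k$ is at Hausdorff distance $O(1)$ from a geodesic with the same endpoints.
\end{lemma}
\begin{proof}
Define $D_j$ by $2D_j=d_j(p,q)+d_j(q,p')-d_j(p,p')$. Then $D_0=0$. For $j<k$, the image of $q$ in $X_j$ is within $D_j+O(1)$ of a point $w$ on a geodesic joining the images of $p$ and $p'$. By (H2), Lemma \ref{lem:green}(3) applies to each pair among $p,w,p'$. So (H3) gives $D_{j+1}\le D_j/4+O(1)$. Hence all the $D_j$ are $O(1)$. The last statement follows because the image of the segment is a continuous path.
\end{proof}

\subsection{Conjugacy of the relators}
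\begin{lemma}\label{lem:conj}
Let $h\in P_k$. Suppose that $u\in G_k$ has finite order or lies in $P_k$, and that $u$ and $h$ are conjugate in $G_{k+1}$. Then $u$ is conjugate to $h^{\pm1}$ in $G_k$.
\end{lemma}
\begin{proof}
We may assume that $u\in hK$. Let $Y$ be the cylinder of $h$. Let $W$ be the cylinder of $u$ if $u\in P_k$, and a $\langle u\rangle$-orbit of diameter $O(1)$ otherwise. Conjugate $u$ by an element of $K$ so that $d(Y,W)$ is within $1/2$ of its infimum. If $W=Y$, we are done, so suppose not. By (H2) and this choice,
\begin{equation}\label{eq:half}
|\tau_{Y'}(Y,W)|\le n/2+O(1)\qquad\text{for all cylinders }Y'\ne Y,W.
\end{equation}

Put $m:=\lfloor n/4\rfloor$. Then $\tau_Y(W,h^mW)=m+O(1)$, and $h^mW=\kappa W$ for $\kappa:=h^mu^{-m}\in K$. By Lemma \ref{lem:green}(1) or (2), there is a cylinder $Y'\ne W,h^mW$ with $|\tau_{Y'}(W,h^mW)|\ge n-O(1)$. Necessarily $Y'\ne Y$. Applying \eqref{eq:half} to $Y'$ and $h^{-m}Y'$, we see that $|\tau_{Y'}(Y,W)|$ and $|\tau_{Y'}(Y,h^mW)|$ are both at least $n/2-O(1)$.

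By (H2), a shortest path from a point of $W$ to $Y$ passes within $O(1)$ of $Y'$. So $\tau_Y(W,Y')=O(1)$. In the same way $\tau_Y(h^mW,Y')=O(1)$. Therefore $m=O(1)$, a contradiction.
\end{proof}

\section{Curves without large twisting}
Call a curve $x$ \emph{reduced} if $|t_a(x)|\le0.6n$ for every curve $a$ that meets it. The goal of this section is the following.

\begin{proposition}\label{prop:period}
If $x$ is reduced, then its image in $G_k$ lies in $P_k$ for some $k$.
\end{proposition}

We assume throughout the section that $x$ is a counterexample. Its lifts to $\tS$ will be called \emph{leaves}. In 4.1, we set up an induction on $k$. In 4.2, we show that a leaf which follows a cylinder in $X_k$ already twists around a curve in $S$. In 4.3, we compare two such leaves. In 4.4 and 4.5, we complete the induction.

\subsection{The inductive statements}
Choose universal constants $E\ll R\ll R'\ll r\ll\theta$, each sufficiently large in terms of the earlier ones, and take $n\gg\theta$. In this section, the constants implied by $O(\cdot)$ do not depend on these five choices. Let $N_k:=\ker(\pi\to G_k)$.

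\begin{defn}
For leaves $\lambda,\lambda'$, we write $\lambda\sim_k\lambda'$ if there are points $p,q\in\lambda$ and $p',q'\in\lambda'$ such that
\begin{itemize}
\item the hyperbolic distances from $p$ to $p'$ and from $q$ to $q'$ are at most $1$;
\item $d_k(p,q)\ge R$ and $d_k(p',q')\ge R$.
\end{itemize}
\end{defn}
This relation is symmetric and $\pi$-invariant, and $\sim_{k+1}$ implies $\sim_k$. We will prove the following for every $k$.
\begin{itemize}
\item[$(A_k)$] If $\lambda=\lambda'$ or $\lambda\sim_k\lambda'$, then every pair of points of $\lambda\cup\lambda'$ is $k$-tame.
\item[$(B_k)$] Suppose that $p,q\in\lambda$ and $p',q'\in\lambda'$ satisfy $d_k(p,p')\le E$, $d_k(q,q')\le E$ and $d_k(p,q)\ge R'$. Then $\lambda\sim_k\nu\lambda'$ for some $\nu\in N_k$.
\item[$(C_k)$] If $\lambda_0\sim_k\lambda_1\sim_k\lambda_2\sim_k\lambda_3\sim_k\nu\lambda_0$ with $\nu\in N_k$, then $\nu=1$.
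\end{itemize}
Statement $(C_k)$ also applies to shorter chains, since a leaf in a chain may be repeated.

Statements $(A_0)$ and $(C_0)$ are trivial. Statement $(B_0)$ is the exponential convergence of geodesics in $\mathbb H^2$. We now fix $k$ and assume $(A_k)$, $(B_k)$ and $(C_k)$.

\subsection{Leaves that follow a cylinder}
For $Y\in\Y_k$, let $I_Y(\lambda)$ be the smallest interval containing $\tau_Y(\lambda)$. We say that $\lambda$ is \emph{active} for $Y$ if $|I_Y(\lambda)|\ge\theta$.

Suppose that $|I_Y(\lambda)|\ge r$. By $(A_k)$, Lemma \ref{lem:tame} and (H2), the image of $\lambda$ passes within $O(1)$ of $h_Y^jo$ for every integer $j\in I_Y(\lambda)$. So $(B_k)$ gives
\begin{equation}\label{eq:overlap}
|I_Y(\lambda)\cap I_Y(\lambda')|\ge r\quad\Longrightarrow\quad\lambda\sim_k\nu\lambda'\ \text{ for some }\nu\in N_k.
\end{equation}

\begin{lemma}\label{lem:axis}
Let $\lambda$ be active for $Y$. There is a unique lift $v\in\pi$ of $h_Y$ with $\lambda\sim_kv\lambda$. Its axis $\alpha=\alpha(\lambda,Y)$ has the following properties.
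\begin{enumerate}
\item $\alpha$ is a lift of a curve other than $x$, and $\lambda$ crosses $\alpha$. Moreover, $|I_\alpha(\lambda)|\ge|I_Y(\lambda)|-r-O(1)$.
\item The image of $\alpha$ in $X_k$ lies within $O(1)$ of $Y$. After adding a constant to $\tau_\alpha$, we have $\tau_Y=\tau_\alpha+O(1)$ on $\alpha$.
\item The endpoints of $I_\alpha(\lambda)$ and $I_Y(\lambda)$ then agree up to $O(\theta)$.
\item If $\lambda'$ is also active for $Y$ and $\lambda\sim_k\lambda'$, then $\alpha(\lambda',Y)=\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $h=h_Y$. By \eqref{eq:overlap}, for each integer $1\le j\le|I_Y(\lambda)|-r$ there is a lift $v_j$ of $h^j$ with $\lambda\sim_kv_j\lambda$. It is unique by $(C_k)$. Put $v:=v_1$. Applying $(C_k)$ to the chain
\[
v_{j+1}\lambda\sim_k\lambda\sim_kv_j\lambda\sim_kv_jv\lambda
\]
gives $v_{j+1}=v_jv$. So $v_j=v^j$, and $v^j\lambda$ comes within hyperbolic distance 1 of $\lambda$ for all these $j$. This gives the inequality in (1).

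The element $v$ is not a proper power, because $h$ is not. If $\alpha$ were a leaf, then $v$ would be conjugate to $x^{\pm1}$, and the image of $x$ would lie in $P_k$. We have excluded this. The rest of (1) follows from Lemma \ref{lem:plane}.

The axis $\alpha$ is within distance 1 of $\lambda$ along $I_\alpha(\lambda)$, except for $O(1)$ at each end. Fix a universal integer $j$ above the threshold in (H2). Every segment of $\alpha$ of length $2j\ell(v)$ has a $\langle v\rangle$-translate within distance 1 of $\lambda$. So the inequality of Lemma \ref{lem:tame} holds for its subsegments. For $p\in\alpha$, this gives
\[
2d_k(p,v^jp)\le d_k(p,v^{2j}p)+O(1).
\]
By (H2), the image of $p$ is therefore within $O(1)$ of $Y$. It follows that $d_k(p,vp)=O(1)$, and so $[p,vp]$ has $d_k$-diameter $O(1)$. This proves (2).

By (2), the interval $I_\alpha(\lambda)$ lies in an $O(1)$-neighborhood of $I_Y(\lambda)$. With (1), this proves (3).

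For (4), let $v'$ be the lift of $h$ associated with $\lambda'$. Then
\[
v\lambda'\sim_kv\lambda\sim_k\lambda\sim_k\lambda'\sim_kv'\lambda',
\]
and $(C_k)$ gives $v=v'$.
\end{proof}

Since $x$ is reduced, part (1) shows that for every leaf $\lambda$ and every $Y\in\Y_k$,
\begin{equation}\label{eq:bound}
|I_Y(\lambda)|\le0.6n+O(\theta).
\end{equation}

\subsection{Parallel leaves}
Two leaves are \emph{parallel at $Y$} if the endpoints of their intervals $I_Y$ agree up to $O(\theta)$. The next lemma prevents two leaves that travel together from going around a relator in opposite directions.

\begin{lemma}\label{lem:parallel}
Let $\lambda$ and $\lambda'$ be active for $Y$. They are parallel at $Y$ in each of the following cases.
\begin{enumerate}
\item They are both active for a second cylinder $Y'\in\Y_k$.
\item There is a leaf $\lambda''$ with $\lambda\sim_{k+1}\lambda''\sim_{k+1}\lambda'$.
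\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that some integer translate of $I_Y(\lambda)$ overlaps each of $I_Y(\lambda)$ and $I_Y(\lambda')$ in length at least $r$. By \eqref{eq:overlap} and Lemma \ref{lem:axis}(4), there are a leaf $\lambda^*$ active for $Y$ and an element $\nu\in N_k$ with
\begin{equation}\label{eq:bridge}
\lambda\sim_k\lambda^*\sim_k\nu\lambda',\qquad \alpha(\lambda,Y)=\alpha(\nu\lambda',Y).
\end{equation}
We call this a \emph{bridge at $Y$}.

\step{Case (1).}
Both intervals come within $O(1)$ of $\tau_Y(Y')$ and have length at least $\theta$. So there is a bridge at $Y$. Similarly, there is a bridge at $Y'$. By $(C_k)$, the two bridges have the same $\nu$. Replacing $\lambda'$ by $\nu\lambda'$ does not change its image in $X_k$. So we may assume that $\lambda$ and $\lambda'$ have a common axis $\alpha$ for $Y$ and a common axis $\alpha'$ for $Y'$.

By Lemma \ref{lem:axis}(2) and (H1), both $|I_\alpha(\alpha')|$ and $|I_{\alpha'}(\alpha)|$ are $O(1)$. Let $a,a'$ be the curves covered by $\alpha,\alpha'$. If the axes crossed, then $t_a(a')$ and $t_{a'}(a)$ would be $O(1)$, while $|t_a(x)|$ and $|t_{a'}(x)|$ are at least $\theta-r-O(1)$. This contradicts (T3).

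Hence $\alpha'$ lies on one side of $\alpha$. Each of $\lambda,\lambda'$ has an endpoint beyond $\alpha'$, and this endpoint projects into $I_\alpha(\alpha')$. By Lemmas \ref{lem:plane}(2) and \ref{lem:axis}(3), the leaves are parallel.

\step{Case (2).}
If $\lambda''$ is active for $Y$, we can treat the two links of the chain separately. So we may assume that $\lambda''=\lambda$ or that $\lambda''$ is not active. Then $I_Y(\lambda)$ and $I_Y(\lambda')$ are within $\theta+O(1)$ of each other. If both are shorter than $3\theta$, we are done. By symmetry, we may assume that $|I_Y(\lambda)|\ge3\theta$. Then there is a bridge at $Y$. Applying $(C_k)$ to
\[
\lambda'\sim_k\lambda''\sim_k\lambda\sim_k\lambda^*\sim_k\nu\lambda'
\]
gives $\nu=1$. Thus $\lambda$ and $\lambda'$ have a common axis $\alpha$ for $Y$.

By Lemma \ref{lem:axis}(2), the hyperbolic 3-neighborhood of $\alpha$ has $d_{k+1}$-diameter $O(1)$, which is less than $R$. So $\lambda$ comes within distance 1 of $\lambda''$ at a point outside this neighborhood. The same is true of $\lambda'$. On a geodesic crossing $\alpha$, such a point has the same projection, up to $O(1)$, as the endpoint on its side.

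If $\lambda''$ crosses $\alpha$, we apply Lemma \ref{lem:plane}(2) to the pairs $\lambda,\lambda''$ and $\lambda'',\lambda'$. Otherwise $\lambda''$ lies on one side of $\alpha$ and has $|I_\alpha(\lambda'')|\le1$. Then Lemma \ref{lem:plane}(2) applies directly to $\lambda,\lambda'$. In both cases, Lemma \ref{lem:axis}(3) finishes the proof.
\end{proof}

\begin{corollary}\label{cor:three}
If $\lambda_1\sim_{k+1}\lambda_2\sim_{k+1}\lambda_3$, then $\tau_Y(\lambda_1\cup\lambda_2\cup\lambda_3)$ has diameter at most $0.6n+O(\theta)$ for every $Y\in\Y_k$.
\end{corollary}
\begin{proof}
Consecutive intervals are within $O(1)$ of each other. The active leaves are parallel and satisfy \eqref{eq:bound}. The other intervals are shorter than $\theta$.
\end{proof}

Together with \eqref{eq:bound} and $(A_k)$, this proves $(A_{k+1})$.

\subsection{The proof of $(C_{k+1})$}
Suppose that $\lambda_0\sim_{k+1}\cdots\sim_{k+1}\lambda_4=\nu\lambda_0$ with $\nu\in N_{k+1}$. Put $\lambda_5:=\nu\lambda_1$, so that $\lambda_4\sim_{k+1}\lambda_5$. Let $\kappa\in K_k$ be the image of $\nu$. If $\kappa=1$, then $(C_k)$ applies. So suppose that $\kappa\ne1$.

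Choose $p\in\lambda_1$ within distance 1 of $\lambda_0$. Then $\nu p$ is within distance 1 of $\lambda_4$. By Lemma \ref{lem:green}(1), there is a cylinder $Y$ with
\begin{equation}\label{eq:turn}
|\tau_Y(p,\nu p)|\ge n-O(1).
\end{equation}
By Corollary \ref{cor:three}, both $\lambda_1$ and $\lambda_4$ must be active for $Y$. Neither $\lambda_2$ nor $\lambda_3$ is active, since otherwise Lemma \ref{lem:parallel}(2) would make all the active leaves among $\lambda_1,\dots,\lambda_4$ parallel. So $I_Y(\lambda_1)$ and $I_Y(\lambda_4)$ are within $O(\theta)$ of each other.

The image of $\lambda_4$ passes within $O(1)$ of $Y$, and that of $\lambda_5$ passes within $O(1)$ of $\kappa Y$. If $\kappa Y\ne Y$, then Lemma \ref{lem:green}(2) contradicts Corollary \ref{cor:three} for $\lambda_4\cup\lambda_5$. Hence $\kappa=h_Y^j$, and $|j|\ge n-O(1)$ by \eqref{eq:turn}.

Now $\lambda_5$ is active for $Y$, so it is parallel to $\lambda_4$. Therefore $I_Y(\lambda_5)=I_Y(\lambda_1)+j$ is within $O(\theta)$ of $I_Y(\lambda_1)$. This contradicts \eqref{eq:bound}, and proves $(C_{k+1})$.

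\subsection{The proof of $(B_{k+1})$}
Let $p,q\in\lambda$ and $p',q'\in\lambda'$ satisfy the hypotheses of $(B_{k+1})$. We proceed in three steps.

\step{Step 1: Lifting to $\dot X_k$.}
We claim that, after translating $\lambda'$ by an element of $N_{k+1}$ and changing the four points, we can arrange that
\begin{equation}\label{eq:lifted}
\dot d_k(p,p')\le E+1,\qquad \dot d_k(q,q')\le E+1,\qquad \dot d_k(p,q)\ge R'/2.
\end{equation}
We work with images in $X_k$, on which $K_k$ acts. There are two cases.
\begin{enumerate}[label=(\alph*)]
\item There are no $Y\in\Y_k$ and $\kappa\in K_k$ such that $\lambda$ and $\kappa\lambda'$ are both active for $Y$.
\item The leaves $\lambda$ and $\kappa\lambda'$ are both active for $Y_0$, for some $Y_0\in\Y_k$ and $\kappa\in K_k$.
\end{enumerate}
In case (b), choose $p_0\in\lambda$ with image within $O(1)$ of $Y_0$. Interchanging $(p,p')$ and $(q,q')$ if necessary, we have $d_{k+1}(p_0,q)\ge R'/2$.

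Call a pair $(\kappa_1,\kappa_2)\in K_k\times K_k$ \emph{admissible} if $\dot d_k(q,\kappa_2q')\le E+1$ and
\begin{itemize}
\item in case (a), $\dot d_k(p,\kappa_1p')\le E+1$;
\item in case (b), $\kappa_1\lambda'$ is active for $Y_0$.
\end{itemize}
Admissible pairs exist. Choose one with $d_k(\kappa_1q',\kappa_2q')$ within $1/2$ of its infimum.

Suppose that $\kappa_1\ne\kappa_2$. Lemma \ref{lem:green}(1) gives a cylinder $Y$ with $|\tau_Y(\kappa_1q',\kappa_2q')|\ge n-O(1)$. It also gives $\omega=h_Y^{\pm n}$ such that neither $(\kappa_1,\omega\kappa_2)$ nor $(\omega^{-1}\kappa_1,\kappa_2)$ can be admissible. From the first pair and Lemma \ref{lem:apex}, we get $\tau_Y(q,\kappa_2q')=O(1)$. Hence
\[
|\tau_Y(q,\kappa_1q')|\ge n-O(1).
\]
From the second pair, we get $\tau_Y(p,\kappa_1p')=O(1)$ in case (a), and $Y\ne Y_0$ in case (b). In both cases, $I_Y(\lambda)$ and $I_Y(\kappa_1\lambda')$ are within $O(1)$ of each other. By \eqref{eq:bound}, the leaves $\lambda$ and $\kappa_1\lambda'$ are both active for $Y$ and are not parallel at $Y$. This is excluded in case (a), and it contradicts Lemma \ref{lem:parallel}(1) in case (b).

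So $\kappa_1=\kappa_2$, and we translate $\lambda'$ by a lift of this element. In case (a), this gives \eqref{eq:lifted}. In case (b), we also replace $p$ by $p_0$, and $p'$ by a point of $\lambda'$ with image within $O(1)$ of $Y_0$.

\step{Step 2: Passing to $X_k$.}
Consider the geodesic quadrilateral in $X_k$ with vertices $p,q,q',p'$. By (H3), the sides $[p,p']$ and $[q,q']$ have $\dot d_k$-diameter $O(E)$. Since the quadrilateral is thin, every point of $[p,q]$ is within $d_k$-distance $O(1)$ of $[p',q']$, unless it is within $\dot d_k$-distance $O(E)$ of $p$ or $q$. Using Lemma \ref{lem:tame}, we find $p_1,q_1\in\lambda$ and $p_1',q_1'\in\lambda'$ with
\[
d_k(p_1,p_1')\le E,\qquad d_k(q_1,q_1')\le E,\qquad \dot d_k(p_1,q_1)\ge R'/2-O(E).
\]
Then $d_k(p_1,q_1)\ge4\dot d_k(p_1,q_1)\ge R'$. By $(B_k)$, after translating $\lambda'$ by an element of $N_k$, we have $\lambda\sim_k\lambda'$.

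\step{Step 3: Measuring the overlap.}
Let $J$ be the nonempty segment of $\lambda$ consisting of the points within hyperbolic distance 1 of $\lambda'$. By thinness of triangles in $\mathbb H^2$, some point of the hyperbolic segment $[p_1,p_1']$ is within $O(1)$ of both leaves. Since geodesics diverge exponentially, this point is within $O(1)$ of $J$.

The pair $p_1,p_1'$ is $k$-tame by $(A_k)$. So Lemma \ref{lem:tame} gives $d_k(p_1,J)=O(E)$. Similarly, $d_k(q_1,J)=O(E)$. Therefore $J$ has $\dot d_k$-diameter at least $R'/2-O(E)>R+2$. On $\lambda$ we have $d_{k+1}=\dot d_k$, by \eqref{eq:bound} and Lemma \ref{lem:green}(3). Hence $\lambda\sim_{k+1}\lambda'$. This proves $(B_{k+1})$ and completes the induction.

\begin{proof}[Proof of Proposition \ref{prop:period}]
Let $u\in\pi$ generate the stabilizer of a leaf $\lambda$. The element $u^n$ is nontrivial in $G_0$ and trivial in $\B$. So for some $k$, its image is a nontrivial element of $K_k$. By Lemma \ref{lem:green}(1), we have $|I_Y(\lambda)|\ge n-O(1)$ for some $Y\in\Y_k$. This contradicts \eqref{eq:bound}.
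\end{proof}

\section{The curve complex $C_n^y$ and the proofs of the main theorems}
In 5.1, we prove Theorem \ref{thm:conn}. In 5.2, we prove Theorem \ref{main1}. In 5.3, we prove a peak reduction lemma, and in 5.4 we deduce Theorem \ref{main2}.

\subsection{The proof that $C_n^y$ is path-connected}
\begin{proposition}\label{prop:unique}
If $y$ is a curve of $\mu$, then $y$ is the only reduced vertex of $C_n^y$.
\end{proposition}
\begin{proof}
Let $x$ be a reduced vertex, oriented so that it is conjugate to $y$ in $\B$. By Proposition \ref{prop:period}, its image lies in some $P_k$. Since $y\in P_0$, both $x$ and $y$ have finite order in $G_j$ for all $j>k$. They are conjugate in $G_j$ for large $j$, so they are conjugate in $G_{k+1}$ by Theorem \ref{thm:DG}(6).

In $G_k$, the element $y$ either has finite order or lies in $P_k$. By Lemma \ref{lem:conj}, it is conjugate to $x^{\pm1}$ in $G_k$. In particular, it has infinite order there. Thus $k=0$, and $x=y$ as curves.
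\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Choose the pants decomposition in 2.1 to contain $y$. By Proposition \ref{prop:unique} and Lemma \ref{lem:length}, every vertex other than $y$ has a shorter neighbor. There are only finitely many curves below any given length. So every vertex is connected to $y$.
\end{proof}

\subsection{The proof of Theorem \ref{main1}}
\begin{proposition}\label{prop:large}
If $f\ne1$ has trivial image in $\Out(\B)$, then $|t_a(f\mu)|\ge0.59n$ for some curve $a$.
\end{proposition}
\begin{proof}
Otherwise, $f(y)$ is a reduced vertex of $C_n^y$ for each curve $y$ of $\mu$. By Proposition \ref{prop:unique}, the class $f$ fixes every curve of a filling system, so it has finite order. It also acts trivially on $H_1(S;\Z/n\Z)$, the abelianization of $\B$. By Serre's lemma, $f=1$ (see \cite[Section 6.4]{FM}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
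We saw in the introduction that $\T$ lies in the kernel. In any coset of $\T$ in the kernel, choose $f$ with $\ell(f\mu)$ minimal. Proposition \ref{prop:large} and Lemma \ref{lem:length} show that $f=1$.
\end{proof}

Corollary \ref{cor:F2} follows, because the one-holed torus has $\Mod(S)=\mathrm{SL}_2(\Z)$, and a matrix of determinant $-1$ is nontrivial modulo $n$.

\subsection{Peak reduction}
\begin{lemma}\label{lem:peak}
Let $z$ be a marking, and let $a\ne b$ be curves with $|t_a(z)|\ge0.59n$. Let $U_a\in\{T_a^{\pm n}\}$ and $U_b\in\{T_b^{\pm n}\}$ satisfy $\ell(U_az)\le\ell(z)$ and $\ell(U_bz)\le\ell(z)$. Then we can label $\{a,b\}=\{c,d\}$ so that
\[
\ell(U_cU_dz)<\ell(z).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:length}, we have $|t_b(z)|\ge n/2-O(1)$. Also, the exponents of $U_a$ and $U_b$ have signs opposite to those of $t_a(z)$ and $t_b(z)$.

If $a$ and $b$ are disjoint, then $t_a(U_bz)=t_a(z)+O(1)$ by (T1). So $U_a$ shortens $U_bz$, as required.

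Otherwise, use \eqref{eq:order} to choose the labels so that $t_d(c)=O(1)$. By (T1) and (T3), there is a universal integer $M$ such that
\begin{equation}\label{eq:stable}
t_c(T_d^jz)=t_c(d)+O(1)\qquad\text{whenever }|t_d(z)+j|\ge M.
\end{equation}
In particular, $t_c(z)=t_c(d)+O(1)$. We consider three cases.

\step{Case 1: $|t_d(z)|\le0.55n$.}
Then $c=a$. By \eqref{eq:stable}, we have $t_c(U_dz)=t_c(z)+O(1)$. So $U_c$ shortens $U_dz$.

\step{Case 2: $|t_c(z)|\le0.55n$.}
Then $d=a$. Put $d':=U_c(d)$. We have $|t_c(d')|\ge0.45n-O(1)$, so $t_{d'}(c)=O(1)$ by \eqref{eq:order}. Now (T2) gives $t_{d'}(U_cz)=t_d(z)+O(1)$. Hence the twist $U_cU_dU_c^{-1}$ about $d'$ shortens $U_cz$.

\step{Case 3: $|t_c(z)|>0.55n$ and $|t_d(z)|>0.55n$.}
Suppose that $t_d(z)>0$; the other sign is symmetric. Put $j:=\lfloor t_d(z)\rfloor-M$ and $w:=T_d^{-j}z$. By \eqref{eq:stable} and Lemma \ref{lem:length}, the map $U_c$ shortens both $w$ and $d$. The marking $U_cU_dz$ is obtained from $U_cw$ by $|j-n|$ twists about $U_c(d)$. Therefore
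\[
\ell(U_cU_dz)\le\ell(U_cw)+|j-n|\,i(d,z)\,\ell(U_cd)<\ell(w)+|j-n|\,i(d,z)\,\ell(d).
\]
On the other hand, Lemma \ref{lem:length} gives $\ell(z)=\ell(w)+(j+O(1))\,i(d,z)\,\ell(d)$. Since $j-|j-n|\ge0.1n-O(1)$, the result follows.
\end{proof}

\subsection{The proof of Theorem \ref{main2}}
\begin{proof}
Let $\widetilde{\mathcal T}$ be the group given by the presentation. The map $\widetilde{\mathcal T}\to\T$ is well defined and surjective. We construct a left inverse $\sigma$.

Define the \emph{height} of $f\in\T$ to be $\ell(f\mu)$. Only finitely many heights lie below any bound. For each $f\ne1$, choose a curve $a$ as in Proposition \ref{prop:large}, and let $e=\pm1$ be such that $T_a^{en}f$ is lower than $f$. Define recursively
\[
\sigma(1):=1,\qquad \sigma(f):=Z_a^{-e}\,\sigma(T_a^{en}f).
\]
Call an edge $\{f,T_b^nf\}$ of the Cayley graph of $\T$ \emph{good} if $\sigma(T_b^nf)=Z_b\,\sigma(f)$. The edges used to define $\sigma$ are good. It suffices to prove that all edges are good.

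Order the edges lexicographically by the larger and then the smaller height of their endpoints. Suppose that there is a minimal edge which is not good. Write it as $\{f,U_bf\}$, where $U_bf$ is no higher than $f$. The identity is strictly lower than every other element, so $f\ne1$. Let $\{f,U_af\}$ be the edge used to define $\sigma(f)$. Since $U_a^{-1}f$ is higher than $f$, we have $b\ne a$.

Apply Lemma \ref{lem:peak} to $z=f\mu$, and consider the square with vertices
\[
f,\qquad U_cf,\qquad U_cU_df,\qquad U_df.
\]
Its edge labels spell out a conjugation relation, which holds in $\widetilde{\mathcal T}$. The edge $\{f,U_af\}$ is good by construction. The two edges at $U_cU_df$ are good by minimality. So the fourth edge is good as well, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H1}]
The first statement follows by abelianizing the presentation. Suppose that $S$ is closed and that there are finitely many $\T$-orbits of curves. Then $\Mod(S)/\T$ is generated by a finite, conjugation-invariant set of elements of finite order. By Dietzmann's lemma, it is finite. This contradicts Humphries \cite{Hum} in genus 2 and Funar \cite{Fun99} in higher genus, who showed that this quotient is infinite for all $n>12$.
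\end{proof}

\end{document}
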